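\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\rd}{{\rm d}}
\newcommand{\ri}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Sine}{{\rm Sine}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp Local Ergodicity of Dyson Brownian Motion\\ and Universality under Finite Variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
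\maketitle

\begin{abstract}
Let $N$ particles follow the Dyson Brownian motion with any parameter $\beta>0$, started from
an arbitrary deterministic configuration. We give a necessary and sufficient condition for the
local statistics at a fixed energy to converge to the $\Sine_\beta$ process. For regular initial
data the condition is $Nt\to\infty$, which is Dyson's prediction with no power or logarithm of
$N$ lost. The proof rests on a convexity property of the transition density and on an optimal
local law valid for all initial data. As an application, we prove bulk universality at fixed
energy for real symmetric Wigner matrices whose entries are only assumed to have finite variance.
\end{abstract}

\section{Introduction}

The local eigenvalue statistics of a large random matrix are expected to depend only on its
symmetry class. In the bulk of the spectrum, most proofs of this fact have three steps.

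\begin{description}
\item[\it Step 1: Local law.] The eigenvalue density is identified on scales close to $1/N$.
\item[\it Step 2: Relaxation.] A small Gaussian matrix is added. The eigenvalues then follow the
Dyson Brownian motion (DBM), which is shown to reach local equilibrium quickly.
\item[\it Step 3: Comparison.] The Gaussian component is removed.
\end{description}

Dyson \cite{Dy} predicted that Step 2 takes a time of order $1/N$. Erd\H os, Schlein and Yau
\cite{ESY} proved that a time $N^{-\zeta}$ suffices for some $\zeta>0$. Their theorem holds for
$\beta\ge1$, after an average over the energy, under three a priori assumptions on the flow.
The time was lowered to $N^{-1+\e}$ for Wigner initial data in \cite{EYY}, and for regular
deterministic data in \cite{LY,ES}. The energy average was removed for Wigner matrices in
\cite{BEYY}, and sharp relaxation rates for them were found in \cite{Bo}. The strongest
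statement for deterministic data known to us is due to Landon, Sosoe and Yau \cite{LSY}. It gives
fixed energy universality for the classical values of $\beta$ and
$N^\e g\le t\le N^{-\e}G^2$, if the initial density is bounded above and below in a window of
size $G$ down to a scale $g\ge N^{-1+\e}$. For $\beta=2$, determinantal formulas give further
sufficient conditions, see \cite{CNV} and, for infinitely many particles, \cite{AL}.

For Wigner matrices, the weakest moment condition so far is that of Aggarwal \cite{Ag}, who
needs $2+\e$ moments. He raised the case of i.i.d.\ entries with finite variance in
\cite[Remark 1.4]{Ag}. Johansson \cite{J} had treated this case for Hermitian matrices with a
Gaussian component of order one.

In this paper we determine exactly when DBM with deterministic initial data is in local
equilibrium. The result holds for all $\beta>0$, at fixed energy, and at all times. We then use
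it to settle the finite variance problem for real symmetric matrices. The main observation is
that the law of DBM at a fixed time is a log-gas tilted by a symmetric log-convex function. The
tilt therefore exerts a force that is \emph{monotone} in the label of the particle, and a
mesoscopic average of this force controls it at every single particle.

Several parts of the proof build on earlier ideas. Local laws for DBM were derived along
characteristics by Huang and Landon \cite{HL}, for $\beta\ge1$ and with logarithmic losses; see
also \cite{HX}. Moment bounds without such losses were obtained in equilibrium in \cite{BMP}.
Our proof of translation invariance is a version of Pfister's form of the Mermin--Wagner
argument \cite{Pf}. Conditioning on the particles outside a block, and interpolating between
boundary conditions, goes back to \cite{BEY,EY}. The two kinds of convexity that we use in that
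step are those of the local relaxation flow \cite{ESY}. This step is also close in spirit to the
uniqueness theorems for stationary log-gases in \cite{EHL,As}. A characterization of
$\Sine_\beta$ by loop equations was recently proved for rational $\beta$ in \cite{BH}. We do not
use these uniqueness theorems.

\section{Statement of Main Results}

\subsection{Local ergodicity of Dyson Brownian motion}

Fix $\beta>0$. For $a_1\le\dots\le a_N$ consider
\be\label{dbm}
\rd x_i=\sqrt{\frac{2}{\beta N}}\,\rd B_i+\frac1N\sum_{j\ne i}\frac{\rd t}{x_i-x_j},
\qquad x_i(0)=a_i .
\ee
This system has a unique ordered strong solution with locally integrable drift \cite{CL}.
For $\beta=1$, $x(t)$ has the law of the spectrum of ${\rm diag}(a)+\sqrt t\,V$, where $V$ is a
GOE matrix with $\E V_{ij}^2=(1+\delta_{ij})/N$.

Let $\bH$ be the upper half plane. For $z\in\bH$ put $m_0(z)=N^{-1}\sum_i(a_i-z)^{-1}$, and let
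$m_t(z)$ be the unique solution in $\bH$ of
\[
m_t(z)=m_0\big(z+t\,m_t(z)\big).
\]
By \cite{Bi}, for $t>0$ the function $m_t$ extends continuously to $\R$, it is the Stieltjes
transform of the probability density $\varrho_t=\pi^{-1}\im m_t$, and it is analytic near each
point where $\varrho_t>0$. We write $\varrho_{sc}$ and $m_{sc}$ for the semicircle density on
$[-2,2]$ and its Stieltjes transform.

Given an energy $E\in\R$ and a number $\varrho>0$, define the point process
\[
X_N=\sum_i\delta_{N\varrho\,(x_i(t)-E)} .
\]
The choice $a=0$, $t=1$, $E=0$, $\varrho=1/\pi$ gives the Gaussian $\beta$-ensemble, which we
call the \emph{reference system}. For it, $X_N$ converges in law in the vague topology
\cite{VV}. The limit is the process $\Sine_\beta$, normalized here to have intensity one.
We say that the \emph{correlation functions converge} if, for all $k$ and all $O\in C_c(\R^k)$,
the expected sum of $O$ over $k$-tuples of distinct particles converges to its value for
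$\Sine_\beta$.

\begin{theorem}[Sharp local ergodicity]\label{thm:main}
Fix $\beta>0$. Let $a$, $t>0$, $E$ and $\varrho>0$ be deterministic and depend on $N$ in an
arbitrary way. Then $X_N$ converges in law to $\Sine_\beta$ if and only if
\be\label{cond}
\frac{\varrho_t(E)}{\varrho}\to1,\qquad Nt\varrho^2\to\infty,\qquad
\frac{m_t'(E)}{N\varrho^2}\to0 .
\ee
In that case the correlation functions converge as well.
\end{theorem}

The first condition fixes the unit of length. The second says that $t$ is much longer than the
microscopic time. The third says that $m_t$ is almost constant over one particle spacing.
The a priori estimates for the proof come from the following result.

\begin{theorem}[Optimal local law]\label{thm:ll}
For $\beta>0$ and $p\ge1$ there is a constant $C=C(\beta,p)$ such that for all $N$, all $a$, all
$t\ge0$ and all $z\in\bH$,
\[
\Big\|\frac1N\sum_i\frac1{x_i(t)-z}-m_t(z)\Big\|_{L^p}\le\frac{C}{N\im z}.
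\]
\end{theorem}

{\it Convention.} An event holds with \emph{overwhelming probability} if its complement has
probability $O(N^{-k})$ for every $k$. Positive constants $C,c$ do not depend on $N$, and their
values may differ between occurrences.

\begin{corollary}\label{cor}
{\rm(i)} For arbitrary deterministic $a$, if $\sqrt N\,t\,\varrho_t(E)^2\to\infty$, then
\eqref{cond} holds with $\varrho=\varrho_t(E)$.

{\rm(ii)} Let $a$ be random and independent of the Brownian motions, and let $Nt\to\infty$.
Suppose that $m_0(E+tw)\to m_*$ in probability for each $w\in\bH$, with a constant $m_*\in\bH$.
Then $X_N$, with $\varrho=\im m_*/\pi$, converges in law to $\Sine_\beta$. If
$|m_0(E+tw)-m_*|\le\e$ holds with overwhelming probability for each $w$ and $\e$, then all
moments of $\int f\,\rd X_N$, $f\in C_c(\R)$, and all correlation functions converge too.
\end{corollary}

\begin{proof}
Part (i) follows from \eqref{ell0} below. For (ii), first let $a$ be deterministic, and assume
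the hypothesis only for $w$ in a countable dense set. By Montel's theorem the convergence is
locally uniform in $w$. Now $m_t(E+t\zeta)$ is the zero of $w\mapsto w-m_0(E+t\zeta+tw)$. By
Rouch\'e's theorem this zero is analytic in $\zeta$ in a fixed disc around $0$, and it tends to
$m_*$ uniformly there. Hence $m_t(E)\to m_*$ and $t\,m_t'(E)\to0$, so \eqref{cond} holds. The
moments converge by \eqref{count} below.

For random $a$, a diagonal argument gives sets ${\cal A}_N$ with $\P(a\in{\cal A}_N)\to1$ such
that the preceding paragraph applies to every sequence $a^{(N)}\in{\cal A}_N$. Under the stronger
hypothesis, $a\in{\cal A}_N$ can be arranged to hold with overwhelming probability. Since there
are only $N$ particles, the complement then does not contribute to the moments.
\end{proof}

For example, let $a_j=\gamma_j$ be the quantiles of the semicircle law, so that
$|m_0-m_{sc}|\le C/(N\im z)$. Let $|E|<2$, $\varrho=\varrho_{sc}(E)$ and $t\to0$. Then local
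equilibrium holds \emph{if and only if} $Nt\to\infty$.

The flow of \cite{ESY} is $e^{-\beta t/4}x(e^{\beta t/2}-1)$. Assumption 2 of
\cite[Theorem 2.1]{ESY} says that $\max_j|x_j-\gamma_j|\le N^{-\mathfrak b}$ with very high
probability. Used at time zero only, it gives the hypothesis of Corollary \ref{cor}(ii) for
$t=N^{-\zeta}$ and every $0<\zeta<\min(\mathfrak b,1)$. So that theorem holds for all $\beta>0$,
without its other assumptions and without the energy average. Our method gives no rate of
convergence, in contrast to \cite{LSY,Bo}.

\subsection{Universality of symmetric Wigner matrices}

Let $H=N^{-1/2}(\xi_{ij})$ be real symmetric, with independent entries for $i\le j$. The
off-diagonal $\xi_{ij}$ have law $\nu$ and the diagonal ones have law $\widetilde\nu$. Neither
law depends on $N$.

\begin{theorem}\label{thm:wig}
Suppose that $\nu$ has mean zero and variance one, and let $\widetilde\nu$ be arbitrary. Let
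$\lambda_i$ be the eigenvalues of $H$. Then for every $|E|<2$ the process
$\sum_i\delta_{N\varrho_{sc}(E)(\lambda_i-E)}$ converges in law to $\Sine_1$, and its correlation
functions converge.
\end{theorem}

\section{Convexity of the Transition Density and Local Equilibrium}\label{sec3}

We pass to microscopic units. Replace $x_i$ and $a_i$ by $N\varrho(x_i-E)$ and $N\varrho(a_i-E)$,
and multiply time by $N\varrho^2$. Then
\be\label{micro}
\rd x_i=\sqrt{2/\beta}\,\rd B_i+\sum_{j\ne i}\frac{\rd u}{x_i-x_j},\qquad
0\le u\le T:=Nt\varrho^2 .
\ee
Let $s_u(z)=\sum_i(x_i(u)-z)^{-1}$, and let $\sigma_u(z)\in\bH$ solve
$\sigma_u(z)=s_0(z+u\sigma_u(z))$. We drop the time when $u=T$. Thus
$\sigma(z)=\varrho^{-1}m_t(E+z/N\varrho)$, and we put $\rho=\pi^{-1}\im\sigma$ on $\R$.
Theorem \ref{thm:ll}, which is proved in Section \ref{sec5}, reads
\be\label{ll}
\|s_u(z)-\sigma_u(z)\|_p\le C_p/\im z .
\ee
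Fix a smooth cutoff $0\le\chi\le1$, equal to one on $[-1,1]$ and supported in $[-2,2]$. If $f$ is
supported in an interval of length $L$, the Helffer--Sj\"ostrand formula with the extension
$(f(x)+\ri yf'(x))\chi(y/L)$ turns \eqref{ll} into
\be\label{hs}
\Big\|\sum_if(x_i)-\int f\rho\Big\|_p\le C_p\sum_{k=0}^2L^k\|f^{(k)}\|_\infty .
\ee
Define
\[
\omega(z)=z+T\sigma(z),\qquad h(\omega)=\omega-Ts_0(\omega),\qquad
\ell(z)=\im\omega(z)\,|h'(\omega(z))|,
\]
so that $h(\omega(z))=z$. The following lemma is proved in the Appendix.

\begin{lemma}\label{lm:flat}
There is a universal $c>0$ with the following property. Let $z,z'\in\overline\bH$,
$\im\omega(z)>0$ and $|z'-z|\le c\,\ell(z)$. Then $\im\omega(z')>0$ and
\[
\ell(z')\ge c\,\ell(z),\qquad
|\sigma(z')-\sigma(z)|\le\frac{4|z'-z|}{\ell(z)}\,\frac{\im\omega(z)}T .
\]
Moreover, if $\rho(0)>0$, then
\be\label{ell0}
\ell(0)=\frac{\pi\rho(0)}{|T^{-1}+\sigma'(0)|},\qquad
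2(\pi\rho(0))^3\,\frac{T^2}N\le\ell(0)\le2\pi\rho(0)T .
\ee
\end{lemma}

Condition \eqref{cond} says that $\rho(0)\to1$, $T\to\infty$ and $\sigma'(0)\to0$. By
\eqref{ell0} it is equivalent to
\be\label{cond2}
\rho(0)\to1,\qquad\ell(0)\to\infty .
\ee
\emph{We assume \eqref{cond2} for the rest of this section.} Put $r=\re\sigma(0)$, which may be
unbounded in $N$. By Lemma \ref{lm:flat}, $\sigma-r\to\ri\pi$ locally uniformly on
$\overline\bH$. Hence, locally uniformly in $z\in\bH$,
\be\label{ll2}
\|s(z)-r-\ri\pi\|_p\le C_p/\im z+o(1).
\ee
Let ${\cal N}(I)$ be the number of particles in a fixed interval $I$. The indicator of $I$ lies
between two functions with integral $|I|+O(1)$, each a sum of $O(\log(2+|I|))$ bumps for which
the right side of \eqref{hs} is $O(1)$. Therefore
\be\label{count}
\limsup_N\big\|{\cal N}(I)-|I|\big\|_p\le C_p\log(2+|I|).
\ee

\subsection{The transport inequality}

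Up to a linear change of time, \eqref{micro} is the radial Dunkl process of type $A_{N-1}$ with
multiplicity $\beta/2$ \cite{De}. By \cite{RV}, for all $\beta>0$ and all $a$, the density of
$x(T)$ on $\{x_1<\dots<x_N\}$ is
\be\label{dens}
{\sf p}(x)={\rm const}\cdot\prod_{i<j}(x_j-x_i)^\beta
\exp\Big(\beta g(x)-\frac{\beta|x|^2}{4T}\Big),
\ee
where $e^{\beta g}$ is a multivariate Bessel function. By R\"osler's theorem \cite{Ro},
$e^{\beta g}$ is the Laplace transform of a compactly supported, permutation invariant
probability measure on $\R^N$. (For $\beta=1,2,4$ it is a spherical integral.) Thus $g$ is smooth,
symmetric and convex. Its gradient is a monotone map, and comparing it at $x$ and at the point
with $x_i,x_j$ exchanged gives $(\partial_ig-\partial_jg)(x_i-x_j)\ge0$. So the forces
$F_i:=\partial_ig(x)-r$ satisfy
\be\label{mono}
F_1\le F_2\le\dots\le F_N .
\ee

Let $\phi:\R\to\R$ be smooth with $|\phi'|\le1/2$. Put $\Phi(x)=(x_i+\phi(x_i))_i$,
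$\phi_{ii}=\phi'(x_i)$, $\phi_{ij}=(\phi(x_i)-\phi(x_j))/(x_i-x_j)$ for $i\ne j$, and
\begin{align*}
B_\phi&=\frac\beta2\sum_{i,j}\phi_{ij}+\Big(1-\frac\beta2\Big)\sum_i\phi_{ii}
+\beta\sum_i\phi(x_i)\Big(r+F_i-\frac{x_i}{2T}\Big),\\
Q_\phi&=(1+\beta)\Big(\sum_{i,j}\phi_{ij}^2+\frac1T\sum_i\phi(x_i)^2\Big).
\end{align*}

\begin{lemma}\label{lm:tr}
For every measurable $\Theta\ge0$ we have
$\E\,\Theta(x)\ge\E\big[\Theta(\Phi(x))\,e^{B_\phi-Q_\phi}\big]$.
\end{lemma}

\begin{proof}
The map $\Phi$ is a diffeomorphism of the ordered chamber, so
$\E\,\Theta=\E[\Theta(\Phi)\,{\sf p}(\Phi)\det\Phi'/{\sf p}]$. The last ratio equals
\[
\prod_{i<j}(1+\phi_{ij})^\beta\prod_i(1+\phi_{ii})\,
\exp\Big(\beta g(\Phi(x))-\beta g(x)-\frac\beta{4T}\sum_i\big(2x_i\phi(x_i)+\phi(x_i)^2\big)\Big).
\]
Now use the convexity of $g$, and $\log(1+y)\ge y-y^2$ for $|y|\le1/2$.
\end{proof}

Fix a smooth $f\ge0$ supported in $[-R,R]$, and define
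\be\label{Theta}
\Theta_u(x)=1-\exp\Big(-\sum_if(x_i-u)\Big),\qquad u\in\R .
\ee

\begin{proposition}[Translation invariance]\label{prop:shift}
For every fixed $u$, $\E\,\Theta_u-\E\,\Theta_0\to0$.
\end{proposition}

\begin{proof}
Add the inequalities of Lemma \ref{lm:tr} for $\pm\phi$ and $\Theta=1$. This gives
$\E[e^{-Q_\phi}\cosh B_\phi]\le1$, and so $\E[e^{-Q_\phi}B_\phi^2]\le2\E Q_\phi$. Next apply the
lemma to $\Theta_0$ and to $1-\Theta_0$, and use $e^{B-Q}\ge1-Q-e^{-Q}|B|$. We get
\be\label{tv}
|\E\,\Theta_0(\Phi(x))-\E\,\Theta_0(x)|\le\E Q_\phi+\sqrt{2\E Q_\phi}.
\ee
Take $\phi(x)=-uK^{-1}\sum_{k=1}^K\chi(x/L_k)$ with $L_k=2^k(1+R+|u|)$ and $K$ large. Then
$\Theta_0\circ\Phi=\Theta_u$. The difference quotients of $\chi(\cdot/L)$ are bounded by
$CL|x_i-\ri L|^{-1}|x_j-\ri L|^{-1}$. For $L\le L'$,
\[
\sum_i\frac1{|x_i-\ri L||x_i-\ri L'|}\le\frac C{L'}\sum_i\int_L^{2L'}\frac{\rd\eta}{x_i^2+\eta^2}
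=\frac C{L'}\int_L^{2L'}\im s(\ri\eta)\,\frac{\rd\eta}\eta .
\]
Expanding the square $\phi_{ij}^2$ and using \eqref{ll2} and $T\to\infty$, we find
\[
\limsup_N\E Q_\phi\le\frac{Cu^2}{K^2}\sum_{1\le k\le l\le K}2^{k-l}(1+l-k)^2\le\frac{Cu^2}K .
\]
Insert this into \eqref{tv} and let $K\to\infty$.
\end{proof}

\subsection{The local Gibbs property}

\begin{lemma}\label{lm:force}
For fixed $y>0$, $\max\{|F_i|:|x_i|\le y\}\to0$ in probability.
\end{lemma}

\begin{proof}
Let $F^*=\max\{F_i:x_i\le y\}$. By reflection symmetry it suffices to show that
$\P(F^*>\e)\to0$ for every $\e>0$. For a large fixed $L$ take
\[
\phi(x)=\phi_0\Big(\frac{x-y}L\Big),\qquad\phi_0(v)=\frac v{((v-1)^2+1)^2},\qquad
\int\phi=\frac{\pi L}2 .
\]
Since $\phi$ has the sign of $x-y$, \eqref{mono} gives
\be\label{key}
\sum_i\phi(x_i)F_i\ge F^*\sum_i\phi(x_i).
\ee
The poles of $\phi$ are $z=y+L+\ri L$ and $\bar z$. Let $\Gamma$ consist of the two positively
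oriented circles of radius $L/2$ around them. Then $|\phi|\le C$ on $\Gamma$ and
$\oint_\Gamma\phi=0$, while the integral of $\phi$ over the upper circle is $\pi L/2$. For real
$x$ we have $\phi(x)=\frac1{2\pi\ri}\oint_\Gamma\phi(w)(x-w)^{-1}\rd w$. Consequently
\[
\sum_i\phi(x_i)=\frac1{2\pi\ri}\oint_\Gamma\phi\,(s-r)\,\rd w,\qquad
\frac12\sum_{i,j}\phi_{ij}+r\sum_i\phi(x_i)
=-\frac1{4\pi\ri}\oint_\Gamma\phi\,\big[(s-r)^2+\pi^2\big]\rd w .
\]
By \eqref{ll2}, for large $N$ the first expression is $\pi L/2+O(1)$ and the second is $O(1)$.
Both errors are meant in $L^1(\P)$, with constants independent of $L$.

The contour formula also gives $|\phi_{ij}|\le CL|x_i-z|^{-1}|x_j-z|^{-1}$. Hence
$\sum_i|\phi_{ii}|\le C\im s(z)$ and $\sum_{i,j}\phi_{ij}^2\le C(\im s(z))^2$. The terms of
$B_\phi$ and $Q_\phi$ containing $1/T$ are at most $C_{L,y}\im s(z)/T$, since $\phi$ decays like
$|x|^{-3}$. So for large $N$,
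\[
\E Q_\phi\le C,\qquad\E\Big|B_\phi-\beta\sum_i\phi(x_i)F_i\Big|\le C .
\]
Lemma \ref{lm:tr} with $\Theta=1$ gives $\E(B_\phi)_+\le1+\E Q_\phi$. Thus
$\E(\sum_i\phi(x_i)F_i)_+\le C$. Also $\sum_i\phi(x_i)\ge L$ outside an event of probability
$C/L$. By \eqref{key}, $\limsup_N\P(F^*>\e)\le C/L+C/(\e L)$. Let $L\to\infty$.
\end{proof}

Fix $n$, and shift the labels so that $x_0$ is the first particle in $[0,\infty)$. By
\eqref{count}, $x_{n+1}$ exists with probability tending to one, and it is tight. We call
$(x_1,\dots,x_n)$ the \emph{block}. All other particles, together with the shift of the labels,
form the \emph{exterior}. Given the exterior, define the \emph{local equilibrium measure}
\[
\mu_{\rm ext}(\rd x_1\cdots\rd x_n)={\rm const}\cdot\prod_{1\le i<j\le n}(x_j-x_i)^\beta
\prod_{i=1}^n\Big(e^{rx_i}\prod_{j\notin[1,n]}|x_i-x_j|\Big)^\beta\rd x_i
\]
on $\{x_0<x_1<\dots<x_n<x_{n+1}\}$.

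\begin{proposition}\label{prop:gibbs}
For fixed $n$, the total variation distance between $\mu_{\rm ext}$ and the conditional law of
the block given the exterior tends to zero in probability.
\end{proposition}

\begin{proof}
By \eqref{dens}, the conditional law has density $e^{\beta w}/\mu_{\rm ext}(e^{\beta w})$ with
respect to $\mu_{\rm ext}$, where $w=g-r\sum_ix_i-|x|^2/4T$ is viewed as a function of the block.
Let $\cal A$ be the event that $x_{n+1}\le L$ and $|F_i|\le\e$ for $1\le i\le n$. Take
$x\in\cal A$, and let $x'$ be any configuration with the same exterior. By the convexity of $g$,
\[
w(x')\ge w(x)-\delta,\qquad\delta:=nL\e+nL^2/4T .
\]
So the density is at most $e^{\beta\delta}$ on $\cal A$, and the distance is at most
$e^{\beta\delta}-1+\P({\cal A}^c\mid{\rm exterior})$. Let $N\to\infty$, using Lemma
\ref{lm:force}, then $\e\to0$, and then $L\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:wig} and Theorem \ref{thm:main}}

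We begin with Theorem \ref{thm:wig}, taking Theorem \ref{thm:main} for granted. For large $K$,
let $e_K$ and $v_K$ be the mean and variance of $\nu$ conditioned on $[-K,K]$. Thus $e_K\to0$ and
$v_K\to1$. Set
\[
W^K_{ij}=N^{-1/2}(\xi_{ij}-e_K){\bf1}(|\xi_{ij}|\le K)\quad(i\ne j),\qquad W^K_{ii}=0 .
\]
Let ${\cal F}_K$ be generated by the diagonal entries and the variables
$\xi_{ij}{\bf1}(|\xi_{ij}|>K)$. Given ${\cal F}_K$, the entries of $W^K$ are independent and
centered, and $H-W^K$ is deterministic. With $K_N=N^{1/6}$ and an independent GOE matrix $V$, put
\[
H(\alpha,b)=H-\alpha W^{K_N}+bV,\qquad G(z)=(H(\alpha,b)-z)^{-1}.
\]
We write $\underline X=N^{-1}\Tr X$. The next lemma is proved in Section \ref{sec:wll}.

\begin{lemma}\label{lm:wll}
Fix $|E|<2$, $\e>0$ and $0<\tau<1/4$. Uniformly in $0\le\alpha,b\le N^{-1/4}$, with overwhelming
probability,
\[
\max_{i,j}|G_{ij}(z)|\le C,\qquad|\underline{G(z)}-m_{sc}(z)|\le\e
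\]
for all $z$ with $|\re z-E|\le(2-|E|)/2$ and $N^{-1+\tau}\le\im z\le1$.
\end{lemma}

Write $G_{vw}=\langle v,Gw\rangle$ and $\eta=\im z$. For any resolvent, $\eta\im G_{vv}$
increases with $\eta$, and $|\partial_\eta G_{vw}|\le\eta^{-1}(\im G_{vv}\im G_{ww})^{1/2}$.
Hence, at fixed $\re z$ and for $\eta\le\eta_0$,
\be\label{down}
|G_{vw}(\eta)|\le\frac{\eta_0}\eta\max\{|G_{vw}(\eta_0)|,|G_{vv}(\eta_0)|,|G_{ww}(\eta_0)|\}.
\ee

\begin{proof}[Proof of Theorem \ref{thm:wig}]
We use the continuity argument of \cite{BY}, keeping the large entries frozen. Let
$W=W^{K_N}$, $v=v_{K_N}$, $t=N^{-3/4}$, and
\[
H_u=(H-W)+e^{-u/2}W+\sqrt{v(1-e^{-u})}\,V,\qquad0\le u\le t .
\]
Let $\Xi(H)=\psi\big(\Tr f(N\varrho_{sc}(E)(H-E))\big)$, where $f\in C_c^\infty(\R)$ and $\psi$
is smooth with polynomially bounded derivatives. Let $\partial_{ij}$ be the derivative in the
entry $H_{ij}=H_{ji}$.

We claim that $|\partial_{ij}^k\Xi|\le N^{C\tau}$ for $k\le3$ with overwhelming probability, both
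at $H_u$ and at all matrices obtained by changing this entry by $O(N^{-1/3})$. By the resolvent
identity, such a change preserves the bound $\max_{k,l}|G_{kl}|\le C$ of Lemma \ref{lm:wll} at
$\eta_0=N^{-1+\tau}$. This bound gives $|\Tr f|\le CN^\tau$. By \eqref{down} and the Ward
identity $\sum_l|G_{kl}|^2=\im G_{kk}/\eta$, it also gives
$|\partial_{ij}^k\Tr G|\le C\eta^{-1}(\eta_0/\eta)^k$ for $k\ge1$ and $\eta\le\eta_0$. The rescaled
$f$ has an almost analytic extension supported in $\{|z-E|\le C/N\}$ whose
$\bar\partial$-derivative is $O(N(N\eta)^4)$. The Helffer--Sj\"ostrand formula then gives
$|\partial_{ij}^k\Tr f|\le CN^{k\tau}$, and the claim follows. On the exceptional event the same
argument gives the bound $N^C$.

Gaussian integration by parts yields
\[
\frac{\rd}{\rd u}\E\,\Xi(H_u)=\frac12\sum_{i\le j}\E\Big[-e^{-u/2}W_{ij}\partial_{ij}\Xi
+\frac{ve^{-u}(1+\delta_{ij})}N\partial_{ij}^2\Xi\Big].
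\]
Condition on ${\cal F}_{K_N}$. If $i<j$ and $|\xi_{ij}|\le K_N$, then $W_{ij}$ has conditional
variance $v/N$ and third absolute moment $O(N^{-4/3})$. By a Taylor expansion in $W_{ij}$, the two
terms cancel up to $O(N^{-4/3+C\tau})$. For all other pairs $W_{ij}=0$. Their expected number is
at most $N+N^2K_N^{-2}$, and each contributes $O(N^{-1+C\tau})$. Thus, for small $\tau$,
\[
|\E\,\Xi(H_t)-\E\,\Xi(H)|\le Ct\,N^{2/3+C\tau}\to0 .
\]
The spectrum of $H_t$ has the law of \eqref{dbm} with $\beta=1$ at time $v(1-e^{-t})$, started
from the spectrum of $H(1-e^{-t/2},0)$. By Lemma \ref{lm:wll}, the stronger hypothesis of
Corollary \ref{cor}(ii) holds with $m_*=m_{sc}(E)$. Hence $\E\,\Xi(H)$ converges to its value for
$\Sine_1$. Bounded $\psi$ give convergence in law. Polynomial $\psi$ give all moments of linear
statistics, and these give the correlation functions by polarization and inclusion--exclusion.
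\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In Steps 1--3 we assume \eqref{cond2} and prove convergence. Step 4 gives the converse. Let $n$ be
large and $D=n^{1/10}$. Constants do not depend on $n$.

\medskip\noindent
{\it Step 1. Typical exteriors.} Call a configuration \emph{regular} if
\[
\big|{\cal N}(I)-|I|\big|\le D\ \text{ for all intervals }I\subset[-n^2,n^2],\qquad
|\re s(\ri n)-r|\le D/n,\qquad\im s(\ri n^2)\le D .
\]
Use \eqref{ll2}, and \eqref{count} with $p=50$ for the $O(n^4)$ intervals with integer endpoints.
This shows that $\lim_n\limsup_N\P(\text{not regular})=0$.

Let $\theta=(n+1)/(x_{n+1}-x_0)$ and $y_j=\theta(x_j-x_0)$, so that $y_0=0$ and $y_{n+1}=n+1$.
In these coordinates $\mu_{\rm ext}$ becomes
\[
\mu_U={\rm const}\cdot\prod_{1\le i<j\le n}(y_j-y_i)^\beta\prod_{i=1}^ne^{\beta U(y_i)}\rd y_i,
\qquad U(y)=\frac{ry}\theta+\sum_{j\notin[1,n]}\log|y-y_j| .
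\]
For a regular configuration, $x_0\le D$, $|\theta-1|\le CD/n$, and the block lies in the convex set
\[
\Omega=\{0<y_1<\dots<y_n<n+1:\ |y_j-j|<3D\text{ for all }j\}.
\]
We claim that it also satisfies, for $0<y<n+1$ and $d=\min(y,n+1-y)$,
\be\label{adm}
\Big|U'(y)-\log\frac{n+1-y}y\Big|\le\frac{C_1D}d,\qquad
-U''(y)\ge c_1\Big(\frac1{d^2}+\frac1{d+D}\Big),
\ee
with universal constants $C_1,c_1$. An exterior satisfying \eqref{adm} is called
\emph{admissible}.

For the second bound, there is an exterior particle at distance $d$ from $y$, and there are at
least $d+D$ of them within distance $C(d+D)$. For the first, put $x=x_0+y/\theta$ and write
\[
\theta U'(y)=r-\re s(\ri n)+\sum_{{\rm all}\ j}k(x_j),\qquad
k(v)=\frac{{\bf1}(v\notin(x_0,x_{n+1}))}{x-v}+\frac v{v^2+n^2}.
\]
For $|v|>n^2$ we have $|k(v)|\le Cn/v^2$, so these particles contribute at most
$C\im s(\ri n^2)/n\le CD/n$. The supremum and the total variation of $k$ are $O(1/d)$. So the
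remaining particles contribute
\[
\int_{-n^2}^{n^2}k(v)\,\rd v+O(D/d)=\log\frac{n+1-y}y+O(D/d).
\]
The logarithm is $O(n/d)$, so dividing by $\theta$ costs another $O(D/d)$. This proves
\eqref{adm}.

\medskip\noindent
{\it Step 2. Comparison of two admissible exteriors.} For $y=(y_1,\dots,y_n)$ ordered, let
$\overline\Theta(y)=n^{-1}\int_\R\Theta_u(y)\,\rd u$, with $\Theta_u$ as in \eqref{Theta}.
Telescoping the product in $\Theta_u$ gives
\[
\overline\Theta(y)=\frac1n\sum_{i=1}^n\int_\R(1-e^{-f(u)})
\exp\Big(-\sum_{j>i}f(u+y_j-y_i)\Big)\rd u .
\]
Hence $0\le\overline\Theta\le2R$. On $\Omega$ there are $O(nD)$ pairs with $|y_j-y_i|\le2R$, so
for $v\in\R^n$,
\be\label{grad}
|v\cdot\nabla\overline\Theta|\le\frac Cn\sum_{i<j:\ y_j-y_i\le2R}|v_j-v_i|
\le C\sqrt{\frac Dn}\Big(\sum_{i<j}\frac{(v_i-v_j)^2}{(y_i-y_j)^2}\Big)^{1/2}.
\ee
We use the Brascamp--Lieb inequality \cite{BL,BoL}: if $\cal H$ is $C^2$ with positive definite
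Hessian on an open convex set, then under the probability measure proportional to
$e^{-\cal H}\rd y$ on that set, $\Var Z\le\E\langle\nabla Z,({\cal H}'')^{-1}\nabla Z\rangle$.

Let $U_0,U_1$ be admissible and $U_\vartheta=(1-\vartheta)U_0+\vartheta U_1$. Consider
$\mu_{U_\vartheta}$ conditioned on $\Omega$. With $d_i=\min(y_i,n+1-y_i)$, its Hamiltonian
satisfies
\[
\langle v,{\cal H}''v\rangle\ge\beta\sum_{i<j}\frac{(v_i-v_j)^2}{(y_i-y_j)^2}
+\beta c_1\sum_iv_i^2\Big(\frac1{d_i^2}+\frac1{d_i+D}\Big).
\]
The first term and \eqref{grad} give $\Var\overline\Theta\le CD/n$. For
$Z=\beta\sum_i(U_1-U_0)(y_i)$, the second term and \eqref{adm} give
\[
\Var Z\le CD^2\sup_\Omega\sum_i\min\Big(1,\frac{d_i+D}{d_i^2}\Big)\le CD^2(D+\log n)\le CD^3 .
\]
The derivative in $\vartheta$ of the mean of $\overline\Theta$ is the covariance of
$\overline\Theta$ and $Z$. Therefore
\be\label{comp}
\big|\mu_{U_0}(\overline\Theta\mid\Omega)-\mu_{U_1}(\overline\Theta\mid\Omega)\big|
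\le CD^2n^{-1/2}.
\ee

\medskip\noindent
{\it Step 3. Identification of the limit.} Write $\approx$ for equality up to an error that
vanishes as $N\to\infty$ and then $n\to\infty$. For a regular configuration,
\[
\frac1n\int_0^n\Theta_u(x)\,\rd u=\overline\Theta(x_1,\dots,x_n)+O(D/n)
=\overline\Theta(y_1,\dots,y_n)+O(D^2/n).
\]
In the first equality the integrands differ only on a set of length $O(D)$. The second follows
from the first inequality in \eqref{grad}, applied along the dilation by $\theta$. By Proposition
\ref{prop:shift}, Step 1 and Proposition \ref{prop:gibbs},
\[
\E\,\Theta_0\approx\E\big[\overline\Theta(y){\bf1}_\Omega(y){\bf1}_{\rm adm}\big]
\approx\E\big[\mu_U(\overline\Theta{\bf1}_\Omega){\bf1}_{\rm adm}\big].
\]
In the same way $\E[\mu_U(\Omega){\bf1}_{\rm adm}]\approx1$. So $\E\,\Theta_0$ is, up to
$\approx$, an average of $\mu_U(\overline\Theta\mid\Omega)$ over admissible $U$. This applies also
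to the reference system, which satisfies \eqref{cond}. By \eqref{comp}, the difference between
the two values of $\E\,\Theta_0$ tends to zero. Hence the Laplace functional of $X_N$ converges
to that of $\Sine_\beta$. The moment bounds \eqref{count} then give the convergence of the
correlation functions.

\medskip\noindent
{\it Step 4. Necessity.} Suppose that $X_N$ converges to $\Sine_\beta$. We use the following
formula, proved in Section \ref{sec:ll} with no assumption on the data. If $\eta=\im z$ and
$\Lambda:=\eta\im\sigma(z)\ge1$, then
\be\label{var}
\eta^2\,\E|s(z)-\E s(z)|^2=\frac1{2\beta}\Big(1-\frac{\eta^2}{\ell(z)^2}\Big)
+O\Big(\frac1\Lambda\Big).
\ee
By \eqref{hs}, a smooth compactly supported linear statistic is within $O(1)$ of a deterministic
number in every $L^p$. Since it converges in law, its moments converge too. In particular,
\be\label{mass}
\limsup_N\Big|\int\chi(x/L)\rho(x)\,\rd x-L\int\chi\Big|\le C .
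\ee
So $\Lambda\ge cL$ at $z=\ri L$, for large fixed $L$ and large $N$.

For $M\ge L$, split $(x-\ri L)^{-1}$ using the cutoff $\chi(x/M)$. The variance of the compactly
supported part converges to its value for $\Sine_\beta$. The other part has standard deviation
$O(1/M)$, by \eqref{hs} and a dyadic decomposition. The same is true for the reference system.
Letting $M\to\infty$, we see that the variances of $s(\ri L)$ in the two systems differ by $o(1)$.

For the reference system, $\ell(\ri L)\to\infty$ by Lemma \ref{lm:flat}. So \eqref{var} forces
$\limsup_NL^2/\ell(\ri L)^2\le C/L$ for our system. Thus $\ell(\ri L)\ge cL^{3/2}$ for large $N$.
Lemma \ref{lm:flat} with $z=\ri L$ and $z'=0$ now gives $\rho(0)>0$ and $\ell(0)\ge cL^{3/2}$.
Since $L$ is arbitrary, $\ell(0)\to\infty$. The same lemma with $z=0$ shows that
$\rho/\rho(0)\to1$ locally uniformly. Then \eqref{mass} gives $\rho(0)\to1$, and \eqref{cond2}
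is proved.
\end{proof}

\section{Local Laws and Proof of Lemma \ref{lm:wll}}\label{sec5}

\subsection{The optimal local law for DBM}\label{sec:ll}

\begin{proof}[Proof of Theorem \ref{thm:ll}]
We prove \eqref{ll}. Let $c_\beta=1/\beta-1/2$ and $\Delta_u=s_u-\sigma_u$. It\^o's formula and
symmetrization of the drift give
\[
\rd s_u(z)=(ss'+c_\beta s'')\,\rd u+\rd M,\qquad
\rd M=-\sqrt{2/\beta}\sum_i\frac{\rd B_i}{(x_i-z)^2}.
\]
Fix $T>0$ and $z\in\bH$, and put $\eta=\im z$ and $\Lambda=\eta\im\sigma_T(z)$. The
characteristic $z_u=z+(T-u)\sigma_T(z)$ satisfies $\sigma_u(z_u)=\sigma_T(z)$. Its height
$\eta_u=\im z_u$ satisfies
\be\label{eta}
\int_0^T\eta_u^{-2}\,\rd u\le1/\Lambda .
\ee
Evaluating all functions at $(u,z_u)$, we have $\Delta_0=0$ and
\be\label{dD}
\rd\Delta=(\Delta s'+c_\beta s'')\,\rd u+\rd M .
\ee
Define
\[
{\cal D}=\frac{\im s}{\eta_u}-s'=\sum_i\frac{-2\ri\eta_u}{(x_i-z_u)^2(x_i-\bar z_u)},\qquad
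q=\frac12\re{\cal D}=\sum_i\frac{\eta_u^2}{|x_i-z_u|^4}.
\]
Let $\widehat q\ge0$ be the deterministic quantity defined like $q$, with $\sigma_u$ in place of
$s_u$. Comparing the sums term by term, we find the cancellation
\[
|\eta_us''-\ri{\cal D}|\le4q .
\]
Let $Y=\eta_u\Delta$ and $Z=Y-\ri c_\beta$. Since $\dot\eta_u=-\im\sigma_u(z_u)$, \eqref{dD}
becomes
\[
\rd Z=\Big(-{\cal D}Z+O(q)+\frac{Y\im Y}{\eta_u^2}\Big)\rd u+\eta_u\,\rd M .
\]
The martingale term has total quadratic variation $(2/\beta)q\,\rd u$. So damping, forcing and
noise all have the same rate $q$.

Fix an integer $k\ge1$. From now on constants depend only on $k$ and $\beta$. The drift of
${\cal V}=(1+|Z|^2)^k$ is at most
\[
q(C_2-{\cal V})+C{\cal V}\frac{|\im Y|}{\eta_u^2}\le\widehat q\,(C_2-{\cal V})
+C_3{\cal V}\dot{\cal E},\qquad
{\cal E}_u:=\int_0^u\Big(\frac{|\im Y_v|}{\eta_v^2}+|q_v-\widehat q_v|\Big)\rd v .
\]
Hence the drift of ${\cal V}e^{-C_3\cal E}$ is at most
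$\widehat q\,(C_2-{\cal V}e^{-C_3\cal E})$. For fixed $N,T,z$ all these quantities are bounded.
Since $\widehat q$ is deterministic and nonnegative, we conclude that
\be\label{lyap}
\E\big[{\cal V}_Te^{-C_3{\cal E}_T}\big]\le C .
\ee

Let $\|\cdot\|_*$ be a norm equivalent to $\sup_\lambda\lambda\,\P(|\cdot|>\lambda)^{1/2k}$, the
weak $L^{2k}$ quasi-norm. Put
\[
\Psi=\sup_{u\ge0,\ w\in\bH}\im w\,\|\im\Delta_u(w)\|_* .
\]
Then $\Psi\le CN<\infty$. The function $\im\Delta_u$ is harmonic. So $\im w\,|\Delta_u'(w)|$ is
bounded by a constant times the mean of $|\im\Delta_u|$ over the circle of radius $\im w/2$
around $w$. Hence
\be\label{der}
\|\Delta_u'(w)\|_*\le C\Psi/(\im w)^2 .
\ee
Together with \eqref{eta} this gives $\|{\cal E}_T\|_*\le C\Psi/\Lambda$. For $K\ge1$ and
$\lambda\le2\Lambda$, \eqref{lyap} now implies
\be\label{tail}
\P(|Y_T|>\lambda)\le\P({\cal E}_T>K)+Ce^{C_3K}\lambda^{-2k}
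\le\Big(\frac{C\Psi/K+C_K}\lambda\Big)^{2k}.
\ee

If $\lambda>2\Lambda$, then $|\im Y_T|>\lambda$ forces $\eta\im s_T(z)>\lambda$, and so
$\lambda<N$. At fixed $\re z$, both $\eta\im s_T$ and $\eta\im\sigma_T$ increase continuously to
$N$ as $\eta\to\infty$. Choose the point above $z$ at which $\eta\im\sigma_T=\lambda/2$. At that
point $|Y_T|>\lambda/2$, and \eqref{tail} applies there. Thus $\P(|\im Y_T|>\lambda)$ obeys the
bound \eqref{tail} for all $\lambda$, with larger constants.

Taking the supremum over $T$ and $z$ gives $\Psi\le C\Psi/K+C_K$, with $C$ independent of $K$.
The choice $K=2C$ shows that $\Psi$ is bounded by a constant. Integrating \eqref{der} down from
$\ri\infty$ gives $\|\Delta_u(w)\|_*\le C/\im w$. This implies \eqref{ll} for $p<2k$.
\end{proof}

\begin{proof}[Proof of \eqref{var}]
Let $J_u=1-us_0'(\omega(z))$. Then $\dot J_u=-J_u\sigma_u'(z_u)$ and $J_T=h'(\omega(z))$. By
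\eqref{dD},
\[
\rd(J\Delta)=J\big(c_\beta\sigma_u''+\Delta\Delta'+c_\beta\Delta''\big)\rd u+J\,\rd M .
\]
Since $\partial_u\log(\eta_u/|J_u|)=-2\widehat q$, we have
$\eta|J_u/J_T|=\eta_u\exp(-2\int_u^T\widehat q\,)\le\eta_u$. At $u=0$ this reads
$\exp(-2\int_0^T\widehat q\,)=\eta/\ell(z)$. By \eqref{ll} and Cauchy's estimates,
$\|\Delta\Delta'+c_\beta\Delta''\|_2\le C\eta_u^{-3}$ and $\E|q-\widehat q\,|\le C\eta_u^{-2}$.
So, by \eqref{eta}, $\eta\Delta_T(z)$ is the sum of a deterministic number, an error of size
$O(1/\Lambda)$ in $L^2$, and a centered stochastic integral with second moment
\[
\frac2\beta\int_0^Te^{-4\int_u^T\widehat q}\;\E q_u\,\rd u
=\frac1{2\beta}\Big(1-e^{-4\int_0^T\widehat q}\Big)+O(1/\Lambda).\qedhere
\]
\end{proof}

\subsection{A weak local law under finite variance}\label{sec:wll}

For a random matrix $X$, write $X=O_\prec(\varphi)$ if, for each $\e>0$ and uniformly in
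deterministic unit vectors $v,w$, we have $|X_{vw}|\le N^\e\varphi$ with overwhelming
probability. We use the following result of He, Knowles and Rosenthal
\cite[Lemma 1.4 and Theorem 1.5(i)]{HKR}. It requires no bound on $A$.

\begin{proposition}\label{prop:hkr}
Let $A$ be a deterministic symmetric matrix. Let $W$ be symmetric with independent centered
entries for $i\le j$, and $\E|\sqrt NW_{ij}|^p\le C_p$ for all $p$. Put $G=(A+W-z)^{-1}$,
${\cal S}(X)=\E[WXW]$ for fixed $X$, and $\Pi(X)=I-(A-z-{\cal S}(X))X$. The equation $\Pi(M)=0$
has a unique solution with $\im M\ge0$. Let $|\re z|\le1/\tau$ and
$N^{-1+\tau}\le\eta=\im z\le1/\tau$. If $\|M\|=O(1)$ and $G-M=O_\prec(\varphi)$ for a
deterministic $\varphi\in[N^{-1},N^{\tau/10}]$, then
\[
\Pi(G)=O_\prec\bigg((1+\varphi)^3\sqrt{\frac{\|\im M\|+\varphi+\eta}{N\eta}}\,\bigg).
\]
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lm:wll}]
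Let $\delta>0$ be small, and let $K$ be a large constant depending on $\delta$. Condition on
${\cal F}_K$ and $V$. Then $H(\alpha,b)=A+W$, where $W=(1-\alpha)W^K$ and $A$ is deterministic.
Let $S_{ij}$ be the conditional variance of $W_{ij}$. With overwhelming probability, the data on
which we condition have the following two properties.
\begin{enumerate}
\item[(a)] $A=A_1+A_2$, where ${\rm rank}\,A_1\le\delta N$ and $\Tr A_2^2\le\delta^2N$.
\item[(b)] $S_{ij}=\varsigma/N+\widetilde S_{ij}$, where $|\varsigma-1|\le\delta$ and
$\|\widetilde S\|\le\delta N^{-1/2}$.
\end{enumerate}
For (a), let $A_1$ contain the off-diagonal entries with $|\xi_{ij}|>\sqrt N$ and the diagonal
entries with $|\xi_{ii}|>N^{1/4}$. Their expected number is $o(N)$. Up to a constant factor,
$\Tr A_2^2$ is at most
\[
\frac1N\sum_{i<j}\xi_{ij}^2{\bf1}(K<|\xi_{ij}|\le\sqrt N)+N(e_K^2+e_{K_N}^2)+\sqrt N+b^2\Tr V^2 .
\]
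The first sum has independent terms bounded by one, and its mean is at most
$N\int_{|x|>K}x^2\rd\nu$. Chernoff's bound gives (a). For (b), note that $S$ is an affine function
of the adjacency matrix of an Erd\H os--R\'enyi graph with edge probability $p=\nu(|x|>K)$. After
centering, this matrix has norm at most $(2\sqrt p+\delta/4)\sqrt N$ with overwhelming
probability, by the F\"uredi--Koml\'os theorem \cite{FK} and Talagrand's concentration inequality
(see \cite[Section 4.4]{AGZ}).

With $\circ$ denoting the entrywise product, we have
${\cal S}(X)=\varsigma\underline X+{\cal R}(X)+S\circ X^{\sf T}$. Here ${\cal R}(X)$ is diagonal
with entries $\sum_k\widetilde S_{ik}X_{kk}$, so by (b) its Hilbert--Schmidt norm is at most
$\delta\max_k|X_{kk}|$. Put $\zeta=z+\varsigma\underline X$ and $R(\zeta)=(A-\zeta)^{-1}$. Then
\be\label{self}
X-R(\zeta)=R(\zeta)\big[{\cal R}(X)X+(S\circ X^{\sf T})X-\Pi(X)\big].
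\ee

{\it A continuity argument.} Let $4c_0$ be the infimum of $\im m_{sc}$ over $0<\eta\le1$ and the
given range of $\re z$, and let $C_0=1+1/c_0$. Fix $\re z$. Let $|\cdot|$ be either the operator
norm or the maximum of the entries. Suppose that $X$ is continuous in $\eta\in[\eta_1,1]$, that
$\im\underline X\ge0$, that $|X|\le1$ at $\eta=1$, and that
\be\label{boot}
\im\zeta\ge c_0\ \text{ and }\ |X|\le2C_0\quad\Longrightarrow\quad|X-R(\zeta)|\le C\delta .
\ee
Then $|X|\le C_0$ and $|\underline X-m_{sc}|\le C\delta$ on all of $[\eta_1,1]$.

Indeed, when the premise of \eqref{boot} holds, we get $|X|\le1/c_0+C\delta\le C_0$. By (a) we
also get $|\underline X+1/\zeta|\le C\delta$, and hence
$|\underline X-m_{sc}|\,|\underline X-1/m_{sc}|\le C\delta$. The second factor is at least
$4c_0$. So $|\underline X-m_{sc}|\le C\delta$ and $\im\zeta\ge2c_0$. The premise holds at
$\eta=1$ and improves itself, so it holds throughout.

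Apply this first to $X=M$ and the operator norm. The solution $M$ is unique and bounded by
$1/\eta$, hence continuous. Since $\|S\circ M^{\sf T}\|\le CN^{-1/2}\|M\|$, \eqref{self} implies
\eqref{boot}. Thus $\|M\|\le C_0$.

{\it Induction on scales.} Let $\gamma=\tau/20$. Suppose that $G=O_\prec(1)$ on $[\eta_2,1]$,
which is trivial for $\eta_2=1$. Let $\eta_1=\max(N^{-\gamma}\eta_2,N^{-1+\tau})$. By
\eqref{down}, $G=O_\prec(N^\gamma)$ on $[\eta_1,1]$. So Proposition \ref{prop:hkr} gives
$\Pi(G)=O_\prec(N^{-\tau/4})$ there.

For deterministic unit vectors $u,w$, the vectors $u^j=(NS_{ij}\bar u_i)_i$ have bounded norm,
and
\[
\big\langle u,(S\circ G^{\sf T})Gw\big\rangle=\frac1N\sum_j(Gu^j)_j(Gw)_j .
\]
By the Schwarz inequality and the Ward identity, this shows that
$(S\circ G^{\sf T})G=O_\prec(N^{3\gamma/2}(N\eta)^{-1/2})=O_\prec(N^{-\tau/4})$.

We use these two bounds with the vectors $R(\zeta')^*v$ and $w$. Here $\zeta'$ and $\eta$ run over
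nets of mesh $N^{-C}$, with $\im\zeta'\ge c_0$ and $\zeta'$ bounded. The matrices involved have
norms and Lipschitz constants at most $N^{C}$, so the bounds extend to the random value
$\zeta'=\zeta$ and to all $\eta\in[\eta_1,1]$. By \eqref{self}, with overwhelming probability,
whenever $\im\zeta\ge c_0$ and $|\underline G|\le2C_0$ we have
\be\label{iso}
|G_{vw}-R(\zeta)_{vw}|\le N^{-\tau/5}+\frac\delta{c_0}\max_k|G_{kk}|\,\max_k|(Gw)_k| .
\ee
For coordinate vectors this is \eqref{boot} in the maximum norm. Hence $\max|G_{ij}|\le C_0$ and
$|\underline G-m_{sc}|\le C\delta$ on $[\eta_1,1]$. Next take coordinate vectors $v$ and a general
$w$ in \eqref{iso}. Since $\delta$ is small, this gives $\max_k|(Gw)_k|\le C$. A last use of
\eqref{iso} gives $|G_{vw}|\le C$ for general $v,w$, which closes the induction.

After finitely many steps we reach $\eta=N^{-1+\tau}$. It remains to take a net in $\re z$ and to
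choose $\delta$ small in terms of $\e$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lm:flat}}

Put $\omega_0=\omega(z)$, $b=\im\omega_0$ and
$\kappa=h'(\omega_0)=1-T\sum_i(a_i-\omega_0)^{-2}$. The imaginary part of $h(\omega_0)=z$ gives
$T\sum_i|a_i-\omega_0|^{-2}=1-\im z/b$. Hence $|\kappa|\le2$ and
\be\label{kap}
\kappa=\frac{\im z}b-\sum_i\frac{2\ri bT}{(a_i-\omega_0)^2(a_i-\bar\omega_0)},\qquad
\re\kappa=\frac{\im z}b+\sum_i\frac{2b^2T}{|a_i-\omega_0|^4}.
\ee
In particular the first sum has modulus at most $2|\kappa|$. For $|\omega-\omega_0|\le b/2$ we
have $|(a_i-\omega)^{-1}-(a_i-\bar\omega_0)^{-1}|\le5b|a_i-\omega_0|^{-2}$. So \eqref{kap} gives
\[
|h(\omega)-z-\kappa(\omega-\omega_0)|
=|\omega-\omega_0|^2\Big|\sum_i\frac T{(a_i-\omega)(a_i-\omega_0)^2}\Big|
\le\frac{4|\kappa|}b|\omega-\omega_0|^2 .
\]
Let $z'\in\bH$ and $|z'-z|\le cb|\kappa|$ with $c$ small. By Rouch\'e's theorem there is
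$\omega'$ with $h(\omega')=z'$ and $|\omega'-\omega_0|\le2|z'-z|/|\kappa|$. By Cauchy's estimate,
$|h'(\omega')|\ge|\kappa|/2$. The number $(\omega'-z')/T=s_0(\omega')\in\bH$ solves the equation
defining $\sigma(z')$, so $\omega'=\omega(z')$. Thus $\ell(z')\ge\ell(z)/4$ and
\[
T|\sigma(z')-\sigma(z)|\le|\omega'-\omega_0|+|z'-z|\le4|z'-z|/|\kappa| .
\]
The case of real $z'$ follows by continuity.

Finally, at $z=0$ we have $b=\pi\rho(0)T$ and $1/\kappa=\omega'(0)=1+T\sigma'(0)$. This gives the
identity in \eqref{ell0}, and $|\kappa|\le2$ gives the upper bound. The Schwarz inequality gives
$\sum_i|a_i-\omega_0|^{-4}\ge1/(NT^2)$, and the lower bound follows from \eqref{kap}. \qed

\end{document}
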